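\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\def\<{\langle}
\def\>{\rangle}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\A{\mathcal A}
\def\X{\mathcal X}
\def\G{\mathcal G}
\def\kf{\mathfrak k}
\def\p{\partial}
\def\n{\nabla}
\def\w{\omega}
\def\ep{\epsilon}
\def\eref{\eqref}
\numberwithin{equation}{section}

\begin{document}

\title{The Yang-Mills measure on a three dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wilson's lattice gauge theory on the three dimensional torus is shown to have a continuum limit for every compact, connected, simply connected structure group and every value of the coupling constant. The lattice fields are interpolated and then smoothed by the Yang-Mills heat equation. The resulting random solutions converge in law, modulo gauge transformations, along the whole sequence of lattice spacings $(2\cdot3^n)^{-1}$. The limit depends neither on the plaquette action nor on the interpolation, and its energy has almost surely the initial singularity of the free field. Solutions issuing from block averages on adjacent scales are compared through an augmented, strictly parabolic equation and a domination inequality. The block averages are controlled by a renormalization group expansion of finite order, and large fields are excluded by reflection positivity.
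\end{abstract}

\tableofcontents

\section{Introduction}

Euclidean Yang-Mills theory on the torus $\T=\R^3/\Z^3$ is described informally by a probability measure on connections. Let $K$ be a compact Lie group with Lie algebra $\kf$, and write $B=dA+A\wedge A$ for the curvature of a $\kf$ valued 1-form $A$. The measure is
\begin{equation}
Z^{-1}\exp\Big(-\frac1{2g^2}\int_\T|B|^2dx\Big)\,\mathcal DA. \label{I1}
\end{equation}
Wilson's lattice theory gives \eref{I1} a meaning for each positive lattice spacing. Our problem is to let the spacing tend to zero when $K$ is not commutative.

One must first decide what is to converge. The field should be as rough as the free field, which in three dimensions cannot be integrated along a curve. So the holonomies themselves are not expected to have useful limits. Charalambous and Gross \cite{CG1} proposed to take holonomies only after the field has been smoothed by the Yang-Mills heat equation
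\begin{equation}
\p_tA(t)=-d_{A(t)}^*B(t). \label{ymh}
\end{equation}
Cao and Chatterjee \cite{CC} accordingly took as state space the set $\X$ of solutions to \eref{ymh} over $(0,\infty)$, modulo gauge transformations. They conjectured \cite[Section 1.6]{CC} that suitable approximations to \eref{I1} are tight in $\X$. We will prove this for Wilson's approximation, with $K=SU(n)$ or any other simply connected compact group. We will prove also that the approximations converge and that the limit is not degenerate.

The argument has four parts.

{\it The augmented equation.} We adapt the method by which Gross \cite{G} solved \eref{ymh} for data in $H_{1/2}$. He adds a term that makes the equation strictly parabolic, measures the roughness of the data by the initial behavior of the curvature, and obtains pointwise bounds by domination with the scalar heat semigroup. His analysis identifies the gauge invariant condition $\int_0\|B(t)\|_\infty dt<\infty$ as the one under which two solutions are easily compared. Our data have a full derivative less than his. Yet this condition survives, because random data of this regularity should produce $\|B(t)\|_\infty\approx t^{-3/4}$. We therefore never put the lattice field into a global gauge. We form its block averages on all scales and use the solution issuing from each of them as the background in an augmented equation for the next finer one. The curvature bound is passed from coarse scales to fine ones.

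{\it The effective action.} On a lattice with $M$ sites per side the plaquette variables have size about $M^{-1/2}$, and there are $3M^3$ of them. An expansion of the effective action to a fixed finite order thus determines the law of the block average up to a small error in total variation. We write the expansion in terms of curvature. Every coefficient except the Gaussian one is then contracted by the renormalization group, and so all of them converge.

{\it Large fields.} The expansion is valid only if all plaquette variables are small. We show that they are small at every scale with overwhelming probability, so that no expansion is needed elsewhere. The effective action forces a large curvature to be nearly constant locally. Reflection positivity shows that it would then, with comparable probability, change sign across a plane. These two statements are incompatible unless large curvature is rare.

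{\it The quadratic term.} Size estimates alone just fail to make the differences between adjacent scales summable. The obstruction is a quadratic form in the curvature. Its mean vanishes by symmetry, and a law of large numbers provides the small power that is missing.

Earlier work on the continuum limit may be summarized as follows. The two dimensional theory is well understood; see \cite{Le} and the universality theorems of \cite{CS,DN}. In three dimensions the limit was obtained by Gross \cite{G83} for $U(1)$ and by King \cite{Ki} for the abelian Higgs model. For non-commutative groups the strongest result known to us is Ba\l aban's ultraviolet stability theorem \cite{Ba3}. It bounds the effective densities uniformly in the spacing, but does not assert that they converge. Cao and Chatterjee \cite{CC} proved tightness in $\X$ on the hypothesis that the approximating fields resemble the free field. Chandra, Chevyrev, Hairer and Shen \cite{CCHS} constructed the three dimensional Langevin dynamic up to a possible explosion time. That approach has recently produced the two dimensional Yang-Mills-Higgs measure \cite{BCHZ} and the limit of the three dimensional lattice dynamic for $U(1)$ \cite{CQS}.

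Several of our tools are borrowed. Smoothing by \eref{ymh} was introduced in lattice physics in \cite{NN,Lu}. The augmented equation goes back to Zwanziger, DeTurck, Donaldson and Sadun; see \cite{G} for its history. The block average is a variant of Ba\l aban's \cite{Ba2}, and Lemma \ref{lemlin} is a form of his analysis of the linear problem \cite{Ba1}. That finitely many orders suffice in a superrenormalizable model is a classical principle \cite{BCG}, and our limiting action is a truncated perfect action in the sense of \cite{HN}. Reflection positivity for gauge fields is due to Osterwalder and Seiler \cite{OS}. Cancellation in the quadratic term was exploited for Gaussian fields in \cite{CC2,CCHS}.

\section{Statement of results}

$K$ will be a compact, connected, simply connected group of unitary matrices, $K\ne\{1\}$, and $\kf$ will carry the Hilbert-Schmidt norm. Two consequences of simple connectivity will be used: $\kf$ has no nonzero Ad invariant vector, and every principal $K$ bundle over $\T$ is trivial. We write $|B|^2=\sum_{i<j}|B_{ij}|^2$. The coupling constant $g>0$ is arbitrary and fixed.

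\subsection{Lattice fields and their interpolation}

\begin{definition}{\rm (Lattice measure) Let $\sigma:K\to[0,\infty)$ be a smooth class function which vanishes only at $1$ and satisfies $\sigma(u^{-1})=\sigma(u)$ and $\sigma(e^Y)=\frac12|Y|^2+O(|Y|^3)$. Wilson's choice is $\sigma(u)={\rm Re\,tr}(1-u)$. A configuration $U$ on $(\Z/N)^3$ assigns to each oriented link $e$ an element $U_e\in K$, which is inverted when $e$ is reversed. Write $U(\gamma)$ for the ordered product along a path $\gamma$. Define
\begin{equation}
\mu_N(dU)=Z_N^{-1}\exp\Big(-\frac N{g^2}\sum_p\sigma(U(\p p))\Big)dU,
\end{equation}
where $p$ runs over the unoriented plaquettes and $dU$ is Haar measure. $\Omega(\ep)$ denotes the set of configurations for which every $U(\p p)$ lies within geodesic distance $\ep$ of $1$. Configurations on a torus will be lifted to $\Z^3$ without comment.}
\end{definition}

\begin{definition}\label{defint}{\rm (Interpolation) An {\it interpolation} assigns to each configuration $U\in\Omega(\ep_0)$ on $\Z^3$, for some $\ep_0>0$, a smooth connection $\A(U)$ over $\R^3$ with a frame at each site, given up to isomorphism, in such a way that

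a) the holonomy along each link $e$ is $U_e$, and $\A(1)$ is flat;

b) $\A$ commutes with changes of frames, with integer translations and with $x\mapsto-x$;

c) in the radial gauge at $0$ the connection form over $\{|x|\le2\}$ is a smooth function of $x$ and of finitely many $U_e$.}
\end{definition}

An interpolation is constructed in Lemma \ref{lemint}. A configuration on $(\Z/N)^3$ yields, after scaling by $1/N$, a gauge orbit of smooth connections over $\T$.

\subsection{The state space}

By R\aa de's theorem \cite{Ra}, equation \eref{ymh} has a unique smooth solution over $[0,\infty)\times\T$ for each smooth initial value.

\begin{definition}{\rm (State space) $\X$ is the set of maps $t\mapsto$ (gauge orbit of $A(t)$), where $A$ is a smooth solution of \eref{ymh} over $(0,\infty)\times\T$. It carries the metric
\begin{equation}
\sum_{j\ge1}2^{-j}\min\Big(1,\ \sup_{1/j\le t\le j}\ \inf_h\|A_1(t)-A_2(t)^h\|_\infty\Big),
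\end{equation}
where $A^h=h^{-1}Ah+h^{-1}dh$ and $h:\T\to K$ is smooth. When $U$ has law $\mu_N$ we denote by $X_N\in\X$ the solution with initial value $\A(U)$. If $U\notin\Omega(\ep_0)$ we take $X_N$ to be the zero solution.}
\end{definition}

\subsection{Main theorem}

\begin{theorem}\label{main} Let $N=2\cdot3^n$. There is a probability measure $\mu$ on $\X$ such that

1$)$ $X_N$ converges in law to $\mu$ as $n\to\infty$.

2$)$ $\mu$ is independent of $\sigma$ and of the interpolation, and is invariant under the isometries of $\T$.

3$)$ For each $\kappa>0$, almost surely $\|B(t)\|_\infty\le t^{-3/4-\kappa}$ for all small $t$.

4$)$ Almost surely
\begin{equation}
\lim_{t\downarrow0}\ t^{3/2}\|B(t)\|_2^2=\frac{2g^2\dim K}{(8\pi)^{3/2}}. \label{free}
\end{equation}
\end{theorem}

For a piecewise $C^1$ loop, a character of $K$ and a time $t>0$, the character of the holonomy of $A(t)$ is a bounded continuous function on $\X$. These are the regularized Wilson loops of \cite{CG1,CC}. The theorem has the following immediate consequences.

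\begin{corollary} The lattice expectation of every product of regularized Wilson loops converges. The measures $\mu$ belonging to different values of $g$ are mutually singular. The $a$-action $\int_0^1t^{-a}\|B(t)\|_2^2dt$ of \cite{G} is almost surely finite if $a<-1/2$ and almost surely infinite if $a\ge-1/2$.
\end{corollary}

\begin{remark}{\rm (Scope) By scaling, the theorem holds on a cubic torus of any size. The spacings are triadic because we need nested blocks of odd side. The estimates are not uniform in the volume, and nothing is asserted about the infinite volume limit or a mass gap. We also do not identify $\mu$ as an invariant measure for the dynamic of \cite{CCHS}.}
\end{remark}

\section{The effective action}\label{seceff}

\subsection{Notation and statement}

\begin{notation}{\rm (Constants) Fix $0<\kappa\le10^{-5}$. A large power $L$ of $3$, depending only on $\kappa$, will be chosen in Section \ref{seclin}. To the lattice $(\Z/M)^3$ we attach the numbers
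\begin{equation}
\beta=M/g^2,\qquad\hbar=1/\beta,\qquad\delta=M^{-1/2+\kappa}.
\end{equation}
Primed letters refer to $M'=M/L$. Constants $C,c$ may depend on $K$, $g$, $\sigma$, $\kappa$ and the interpolations, but never on the sizes of the lattices. All assertions are made for $M$ larger than such a constant. We put $\<x\>=1+|x|$. The position of a link or plaquette is its lowest corner, $d$ is the lattice coboundary, and $\tau_x$ is the translation that brings $x$ to the origin.}
\end{notation}

\begin{notation}{\rm (Axial gauge) Let $\gamma_{xy}$ be the path in $\Z^3$ from $x$ to $y$ that moves in the directions $1,2,3$ in this order. The axial gauge at $x$ keeps the frame at $x$ and makes $U=1$ along all $\gamma_{xy}$. Let $F^x(U)$ be the family of the $\log U(\p p)$ in this gauge, translated by $\tau_x$, and let $F=F^0$. A gauge transformation rotates all components of $F^x$ by the same element of Ad$\,K$.

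In the axial gauge at $0$ each $U_e$ is an ordered product of $O(\<e\>)$ factors $e^{\pm F_p}$ with $|p|\le|e|+2$. Write $(IF)_e$ for the corresponding sum of the $\pm F_p$. Then $Id\alpha-\alpha$ is exact for every lattice 1-form $\alpha$. If $U\in\Omega(\delta)$ then in this gauge
\begin{equation}
U=e^\alpha,\qquad|\alpha_e|\le C\delta\<e\>,\qquad F_p=(d\alpha)_p+O(\delta^2\<p\>^2). \label{ax}
\end{equation}}
\end{notation}

\begin{notation}{\rm (Block averages) Let $\Pi$ be the nearest point projection onto $K$ from a small tubular neighborhood in the space of matrices, and put $\Pi=1$ elsewhere. Let $\Box_y$ be the cube of $L^3$ sites centered at $Ly$. For a link $b=(y,y')$ define
\begin{equation}
\bar U_b=\Pi\Big(L^{-3}\sum_{x\in\Box_y}U(\gamma_{Ly,x})\,U([x,x'])\,U(\gamma_{Ly',x'})^{-1}\Big),\quad x'=x+L(y'-y).
\end{equation}
This depends only on the links within $\Box_y\cup\Box_{y'}$. It commutes with the coordinate reflections, and it is gauge covariant on $\Omega(\ep)$ for small $\ep$. There one has
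\begin{equation}
\bar U_b=U([Ly,Ly'])+O(\ep),\qquad\bar U\in\Omega(C_1\ep). \label{av}
\end{equation}
Up to an exact form, its linearization at $U=1$ is
$$(Q_L\alpha)_b=L^{-3}\sum_{x\in\Box_y}\alpha([x,x']).$$
For odd $\ell$ one has $Q_LQ_\ell=Q_{L\ell}$ and $dQ_\ell=Q_\ell^{(2)}d$, where $Q^{(2)}_\ell$ averages the flux through $\ell^3$ squares of side $\ell$. The kernel of $Q^{(2)}_\ell$ is nonnegative, with row sums $\ell^2$ and column sums $\ell^{-1}$.

Let $U_0$ have law $\mu_N$ and let $U_{k+1}=\bar U_k$. Then $U_k$ lives on $(\Z/N_k)^3$. We call the numbers $N_k$ {\it levels} and write $\delta_k=N_k^{-1/2+\kappa}$. In the first step we use as block side the power of $3$ in $[L,L^2)$ that makes $N_1$ of the form $2L^j$. Only finitely many sides occur, and we will not distinguish this step in the notation.}
\end{notation}

\begin{notation}{\rm (Local polynomials) Let $z_i\in\kf$ be variables indexed by cells of the infinite lattice. A term of {\it type} $(m,l)$ and {\it weight} $m+2l$ is an expression $\hbar^l\sum P_{i_1\dots i_m}(z_{i_1},\dots,z_{i_m})$ with multilinear coefficients such that
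\begin{equation}
\|P\|_a=\sum|P_{i_1\dots i_m}|\,\max_j\<i_j\>^a<\infty\quad\text{for all }a\ge0.
\end{equation}
A {\it local polynomial} is a sum of terms of weight less than $20$. In algebraic operations the terms of higher weight are discarded. Boundedness and convergence refer to all the norms $\|\cdot\|_a$. One type is {\it earlier} than another if it has smaller weight, or the same weight and smaller $l$.

A {\it density} is a real, Ad invariant local polynomial $s=\sum s_{m,l}$ in the plaquette variables, with $m\ge2$ in every term. It defines on each lattice $(\Z/M)^3$ a gauge invariant action and a probability measure,
\begin{equation}
S(U)=\sum_{x\in(\Z/M)^3}s(F^x(U),\hbar),\qquad\nu_{M,s}=Z^{-1}1_{\Omega(\delta)}e^{-\beta S}dU.
\end{equation}}
\end{notation}

\begin{theorem}\label{thmeff} There are densities $s^{(k)}$, depending on $N$ only through the first block side, with the following properties. As $k\to\infty$ they converge to a density $s^\infty$ which is independent of $\sigma$ and of the first block side. With $\nu_k=\nu_{N_k,s^{(k)}}$ one has
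\begin{equation}
\mu_N\big(U_k\in\cdot\ ,\ U_j\in\Omega(\delta_j)\text{ for all }j\le k\big)\le(1+CN_k^{-4})\,\nu_k. \label{upper}
\end{equation}
\end{theorem}

The rest of this section contains the proof.

\subsection{The linear problem}\label{seclin}

For odd $\ell$ and a square summable 1-form $\w$ on $\Z^3$ define
\begin{equation}
(\w,D_\ell\w)=\ell\min\{\|d\alpha\|_2^2:Q_\ell\alpha=\w\},
\end{equation}
and let $H_\ell\w=d\alpha$ for a minimizer $\alpha$. Both operators annihilate exact forms. We use the same letter for a convolution operator and for its Fourier symbol.

\begin{lemma}\label{lemlin} The symbols $D_\ell(\theta)$ are smooth and converge in $C^\infty$ as $\ell\to\infty$. For $\theta\in[-\pi,\pi]^3$ and all $a$,
\begin{gather}
d^*d\le D_\ell(\theta)\le(1+C|\theta|)\,d^*d, \label{ell}\\
|H_\ell(p,b)|\le C_a\ell^{-2}\<p/\ell-b\>^{-a}, \label{Hb}
\end{gather}
with absolute constants. Moreover $\ell^2H_\ell(p,b)$ converges when $\ell\to\infty$ and $p/\ell$ converges, the orientation of $p$ being fixed.
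\end{lemma}

\begin{proof} Schur's test gives $\|Q_\ell^{(2)}\|^2\le\ell$, which is the first inequality in \eref{ell}. Put $\theta_n=\theta+2\pi n$, where $n\in\Z^3$ and $|n_\mu|<\ell/2$. Define
$$\p_\mu(\theta)=\ell(e^{i\theta_\mu/\ell}-1),\quad v_\mu=\frac{e^{i\theta_\mu}-1}{\p_\mu},\quad u=\prod_\mu\frac{\sin(\theta_\mu/2)}{\ell\sin(\theta_\mu/2\ell)},$$
and let $m_n$ be the diagonal matrix with entries $(uv_\mu)(\theta_n)$. After Fourier transformation on $\ell^{-1}\Z^3$ the problem is to minimize $\sum_n|\p(\theta_n)\wedge a_n|^2$ over $a_n\in\mathbb C^3$, subject to $\sum m_na_n=\hat\w(\theta)$.

Take $|\theta_\mu|\le3\pi/2$. Then $m_0^{-1}$ has bounded derivatives of all orders, every derivative of $m_n$ is $O(\prod_\mu\<n_\mu\>^{-1})$, and $|\p(\theta_n)|\asymp|n|$ for $n\ne0$. All of this is uniform in $\ell$. The change $a_n\mapsto a_n+\p(\theta_n)\lambda_n$ preserves the constraint if $\sum u(\theta_n)\lambda_n=0$, and this leaves the $\lambda_n$ with $n\neq0$ free. We may therefore add $\sum_{n\ne0}|\overline{\p(\theta_n)}\cdot a_n|^2$ to the functional without changing the minimum or the minimizing curvature. The augmented functional is
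$$\sum_{n\ne0}|\p(\theta_n)|^2|a_n|^2+Y^*EY,\qquad Y=\hat\w-\sum_{n\ne0}m_na_n,$$
where
$$Y^*EY=|\p(\theta)\wedge m_0^{-1}Y|^2=\sum_{\mu<\nu}|uv_\mu v_\nu|^{-2}|(dY)_{\mu\nu}|^2.$$
Put $\Sigma=\sum_{n\ne0}|\p(\theta_n)|^{-2}m_nm_n^*$. The Euler equations give
$$Y=(1+\Sigma E)^{-1}\hat\w,\qquad a_n=|\p(\theta_n)|^{-2}m_n^*EY\ \ (n\neq0),\qquad D_\ell=E(1+\Sigma E)^{-1}.$$
Since $\Sigma,E\ge0$ we have $\det(1+\Sigma E)\ge1$. So these expressions are smooth, uniformly in $\ell$, and converge with all derivatives. The choice $a_n=0$ for $n\ne0$ shows that $D_\ell\le E$, which completes \eref{ell}.

Each derivative of the matrix $\hat\w\mapsto\p(\theta_n)\wedge a_n$ is bounded by a constant times $\<n\>^{-1}\prod\<n_\mu\>^{-1}\le\prod\<n_\mu\>^{-4/3}$, which is summable. For $p/\ell=x$ in the unit cell, $\ell^2H_\ell(p,\cdot)$ is the sequence of Fourier coefficients of the periodic matrix function $\sum_ne^{i\theta_n\cdot x}\p(\theta_n)\wedge a_n$. This proves \eref{Hb}. The last assertion follows by dominated convergence.
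\end{proof}

Define the density of type $(2,0)$
\begin{equation}
\mathsf s_\ell(F)=\frac\ell2\sum_p|(H_\ell IF)_p|^2,
\end{equation}
where $p$ runs over the plaquettes positioned in the block of side $\ell$ at the origin. By Lemma \ref{lemlin} it converges as $\ell\to\infty$, and $\sum_x\mathsf s_\ell(\tau_xd\alpha)=\frac12(\alpha,D_\ell\alpha)$.

Let $\alpha^*$ minimize $(\alpha,D_\ell\alpha)$ subject to $Q_L\alpha=\w$. Since $Q_LQ_\ell=Q_{L\ell}$, we have $H_\ell\alpha^*=H_{L\ell}\w$ and $d\alpha^*=Q_\ell^{(2)}H_{L\ell}\w$. To evaluate $d\alpha^*$ in $\Box_y$ we may put $\w$ into the axial gauge at $y$. This writes $d\alpha^*=\mathsf H_\ell\,d\w$, with a kernel that converges as $\ell\to\infty$, and we obtain
\begin{gather}
|\mathsf H_\ell(p,q)|\le C_aL^{-2}\<p/L-q\>^{-a}, \label{H1}\\
L\sum_{x\in\Box_0}\mathsf s_\ell(\tau_x\mathsf H_\ell\,d\w)=\mathsf s_{L\ell}(d\w). \label{s2}
\end{gather}
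The constants in \eref{H1} are independent of both $\ell$ and $L$. In particular the row sums of $|\mathsf H_\ell|$ are at most $C_0L^{-2}$, with an absolute constant $C_0\ge1$. We now fix $L$ so that
\begin{equation}
L\ge2C_0^{20}\quad\text{and}\quad L^\kappa\ge3. \label{L}
\end{equation}

For $P$ of type $(m,l)$ put
\begin{equation}
(\mathcal L_\ell P)(F)=L^{1-l}\sum_{x\in\Box_0}P(\tau_x\mathsf H_\ell F).
\end{equation}

\begin{lemma}\label{lemcon} $($Contraction$)$ If $m\ge2$ and $(m,l)\ne(2,0)$ then
$$\|\mathcal L_\ell P\|_0\le\tfrac12\|P\|_0,\qquad\|\mathcal L_\ell P\|_a\le\tfrac12\|P\|_a+C_a\|P\|_0.$$
\end{lemma}

\begin{proof} The norm of $\mathcal L_\ell$ for $\|\cdot\|_0$ is at most $C_0^mL^{4-l-2m}$, and $4-l-2m\le-1$. For the second inequality use \eref{H1} together with
$$\max_j\<q_j\>^a\le(2/L)^a\max_j\<p_j\>^a+C_a\max_j\<q_j-(p_j+x)/L\>^a.$$
\end{proof}

\subsection{One step}

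Write $\n_e$ for the $\kf$ valued derivative with respect to $U_e\mapsto e^YU_e$.

\begin{lemma}\label{lemtay} $($Taylor expansion$)$ Let $U\in\Omega(C\delta)$ be given in any gauge in which $U=e^\alpha$ with $|\alpha_e|\le C\delta\<e\>$. Let $P$ be a local polynomial and let $n\le20$. Then $P(F^x(U),\hbar)$ differs by $O(\delta^n\<x\>^n)$ from the terms of weight less than $n$ in its Taylor series in $(\alpha,\hbar)$. These terms form a local polynomial in $\tau_x\alpha$ which depends linearly and continuously on $P$. The same holds for $\n_eS$ with $x=e$. Moreover $\sum_{e'}|\n_e\n_{e'}S|\le C$.
\end{lemma}

\begin{proof} A monomial whose plaquettes lie within distance $\rho\ge1$ of $x$ is a smooth function of $O(\rho)$ links, with bounded derivatives. On each of these links $|\alpha_e|\le C\delta\rho\<x\>$. If $\delta\rho^2\<x\>$ is small then Taylor's theorem bounds the remainder by $C(\delta\rho^2\<x\>)^n$. If it is not small then the monomial and its Taylor polynomial obey this bound separately. The rapid decrease of the coefficients absorbs all powers of $\rho$, and $\hbar\le C\delta^2$. A monomial contributes to $\n_eS$ only if $|x-e|\le C\rho$, so the remaining assertions follow in the same way.
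\end{proof}

By composition, the lemma remains true when the links are smooth functions of boundedly many nearby variables, and when these variables are shifted by local polynomials in the curvature of another configuration.

\begin{proposition}\label{propstep} To each density $s$ with $s_{2,0}=\mathsf s_\ell$ there corresponds a density $s'$, independent of $M$, such that

a$)$ $s'_{2,0}=\mathsf s_{L\ell}$, and for all other types
\begin{equation}
s'_{m,l}=\mathcal L_\ell s_{m,l}+\mathcal N_{m,l}. \label{tri}
\end{equation}
Here $\mathcal N_{m,l}$ is a continuous function of $\ell\in\{1,3,\dots,\infty\}$ and of the terms of $s$ of earlier type.

b$)$ The image of $\nu_{M,s}$ under $U\mapsto\bar U$, restricted to $\Omega(\delta')$, is at most $(1+CM^{-4})\nu_{M',s'}$. This holds uniformly in $\ell$ and in $s$ ranging over a bounded set.
\end{proposition}

\begin{proof} {\it Step 1. Coordinates.} Gauge transformations which are trivial at the block centers leave $\bar U$ unchanged. So we may integrate in the gauge where $U=1$ on the paths $\gamma_{Ly,x}$, $x\in\Box_y$. Write $U_e=e^{\zeta_e}$ for the other links within a block. Among the $L^2$ links joining the two blocks of a coarse link $b$, denote the central variable by $u_b$ and write the others as $e^{\zeta_e}u_b$.

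If $\zeta=0$ then $\bar U_b=u_b$. For small $\zeta$ the map $u_b\mapsto V_b:=\bar U_b$ is therefore a diffeomorphism of $K$, and it involves no other central variable. Thus $(V,\zeta)$ are coordinates. Haar measure is a constant times $\exp(\sum_yj_y)\,dV\,d\zeta$, where $j_y$ is a smooth gauge invariant function of the variables near $y$. Put $f=S-\hbar\sum j_y$.

Write $V=e^\w$ and linearize at $\w=\zeta=0$. The Hessian of $f$ in $\zeta$, at $\hbar=0$, is given by $(\zeta,J\zeta)=(\alpha,D_\ell\alpha)$, where $\alpha$ vanishes on the block trees and $Q_L\alpha=0$. If such a form is closed on two adjacent blocks then it vanishes within each of them and is constant on the links between them. The constraint makes this constant zero. Hence $\|\zeta\|_2\le C\|d\alpha\|_2$, and $J\ge c$ by \eref{ell}. For $0\le\lambda\le1$ the operator $J_\lambda=1-\lambda+\lambda J$ is a convolution on the coarse lattice with a smooth positive matrix symbol. So $J_\lambda^{-1}$ has a rapidly decreasing kernel, which depends continuously on $\lambda$ and $\ell$.

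The minimizer $\alpha^*$ corresponds to $\zeta=\mathsf Z\w$, where $\mathsf Z$ has a rapidly decreasing kernel and annihilates exact forms. Define $\zeta^*(V)$ on the block $\Box_0$ as $\mathsf ZIF(V)$, and on the other blocks by translation. This is gauge covariant and $O(\delta)$ for $V\in\Omega(\delta')$. We use $\xi=\zeta-\zeta^*(V)$ as variable of integration.

Fix $V\in\Omega(\delta')$. For a suitable constant $\Lambda$ the box $\{|\xi_i|\le\Lambda\delta\text{ for all }i\}$ contains every $\xi$ for which $U\in\Omega(\delta)$. On this box $U\in\Omega(C\delta)$. Let $E_\lambda$ denote expectation on the box with weight $e^{-\beta f_\lambda}$, where
$$f_\lambda(\xi)=(1-\lambda)\tfrac12\|\xi\|_2^2+\lambda\big(f(V,\xi)-f(V,0)\big).$$
Lift to the infinite lattice, put $V=e^\w$ into the axial gauge at $0$, and rotate the $\xi_i$ accordingly. By Lemma \ref{lemtay},
\begin{equation}
\p_if_\lambda=(J_\lambda\xi)_i+\lambda W_i(\w,\xi,\hbar)+O(\delta^{20}\<i\>^{20}). \label{grad}
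\end{equation}
Here $W_i$ is a local polynomial centered at $i$. All its terms have weight at least $2$, because the shift by $\zeta^*$ has removed the term linear in $\w$. Likewise $\p_if_\lambda=(J_\lambda\xi)_i+O(\delta^2\<i\>^2)$.

{\it Step 2. The fluctuation is small.} We claim that for each fixed $\ep>0$
\begin{equation}
E_\lambda1_{\{\max_i|\xi_i|>\ep\delta\}}\le CM^3e^{-c_\ep M^{2\kappa}}. \label{small}
\end{equation}
Let $\chi_i=(1+\gamma|i|)^{-3}$ on the fundamental domain centered at $0$, and let $Y=\sum\chi_i^2|\xi_i|^2$. By Schur's test $\chi J_\lambda\chi^{-1}-J_\lambda$ has norm $O(\gamma)$. So for a small fixed $\gamma$,
$$\sum_i\chi_i^2(\xi_i,\p_if_\lambda)\ge cY-o(\delta^2).$$
The error includes the variables outside the fundamental domain. The Hessian of $f_\lambda$ is bounded, by Lemma \ref{lemtay}. Hence, for a small fixed $t$, the map $\xi_i\mapsto(1-t\chi_i^2)\xi_i$ lowers $f_\lambda$ by at least $c'Y-o(\delta^2)$. This map takes the box into itself, and its Jacobian is bounded below because $\sum\chi_i^2\le C$. The event that $|\xi_i|>\ep\delta$ for some $i$ in $\Box_0$ therefore has probability at most $Ce^{-c_\ep\beta\delta^2}$. Summation over the blocks gives \eref{small}.

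For $p$ in $\Box_0$ we have $F_p(U)=(\mathsf H_\ell F(V))_p+O(\max|\xi_i|)+O(\delta^2)$. The first term is at most $C_0L^{-2}\delta'\le\delta/2$. The same applies to every block. By \eref{small} with $\lambda=1$, we may therefore replace the condition $U\in\Omega(\delta)$ by the box, with a relative error smaller than any power of $1/M$.

{\it Step 3. Expectations are local polynomials.} Define a linear map $\mathcal T$ on local polynomials in $(\w,\xi,\hbar)$. It fixes the terms which are free of $\xi$. On terms of degree $n\ge1$ in $\xi$ it is
\begin{equation}
\mathcal TP=\frac1n\sum_{i,j}(J_\lambda^{-1})_{ij}\,(\hbar\p_j-\lambda W_j)\cdot\p_iP. \label{T}
\end{equation}
Then
\begin{equation}
E_\lambda P=E_\lambda\mathcal TP+O(\delta^{20}). \label{SD}
\end{equation}
Indeed, write $P=n^{-1}\sum\xi_i\cdot\p_iP$, express $\xi_i$ through \eref{grad}, and integrate $\p_jf_\lambda$ by parts. To avoid the boundary, insert a smooth cutoff in $\xi_j$ which equals one for $|\xi_j|\le\Lambda\delta/2$. Its effect is negligible by \eref{small}. Each variable of the torus has many copies in the lift. But a contraction between different copies involves an index at distance at least $M'/2$ from the origin, and so it is negligible too. The discarded terms have weight at least $20$. This proves \eref{SD}.

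The first summand in \eref{T} preserves weight, lowers the degree in $\xi$, and raises the power of $\hbar$. The second raises weight. After a bounded number of applications of $\mathcal T$ no $\xi$ remains. Thus $E_\lambda P$ agrees, to within $O(\delta^{20})$, with a local polynomial in $(\w,\hbar)$ whose coefficients do not depend on $M$.

{\it Step 4. The new density.} Differentiation in $\lambda$ shows that, up to a constant independent of $V$, the quantity $-\hbar\log\int_{\rm box}e^{-\beta f}d\xi$ equals
\begin{equation}
f(V,0)+\int_0^1E_\lambda\sum_i\Big(\xi_i,\int_0^1\p_if(V,t\xi)dt-\tfrac12\xi_i\Big)d\lambda. \label{fe}
\end{equation}
Collect the summands of \eref{fe} which belong to the block $\Box_y$. Their sum is gauge invariant. By Lemma \ref{lemtay} and Step 3 it equals $w(\w,\hbar)+O(\delta^{20})$, where $\w$ is the potential of $\tau_yV$ in the axial gauge and $w$ is an Ad invariant local polynomial. By invariance, $w$ has no term linear in $\w$.

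We must see how $w$ depends on $s$. At $\xi=0$ the linear part of $F^x(U)$ is $\tau_x\mathsf H_\ell d\w$. So the contribution of $f(V,0)$ to $w_{m,l}$ is $\sum_{x\in\Box_0}s_{m,l}(\tau_x\mathsf H_\ell d\w)$, plus terms determined by the $s_{m',l}$ with $m'<m$, plus a Jacobian term if $l=1$.

In the second part of \eref{fe} the integrand is a quadratic form in $\xi$ plus terms of the form $\xi\cdot W$. One application of $\mathcal T$ turns the quadratic form into a constant multiple of $\hbar$ and further terms $\xi\cdot W$. All these terms have weight at least $3$ and contain $\xi$. A term $s_{m,l}$ of weight $n$ enters $W$ only with the factor $\hbar^l$ and in weight at least $n-1$. If it enters at a later application of $\mathcal T$, the result has weight greater than $n$. If it enters one of the terms $\xi\cdot W$, then the removal of $\xi$ raises either the weight or the power of $\hbar$. In both cases it affects only types later than $(m,l)$. This part of \eref{fe} also has no term of type $(2,0)$.

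Now $\beta=L\beta'$ and $\hbar=\hbar'/L$. Put $\tilde s=\mathsf s_{L\ell}+\sum_{(m,l)\ne(2,0)}\mathcal L_\ell s_{m,l}$ and expand
$$Lw(\w,\hbar'/L)-\tilde s(F(e^\w),\hbar')$$
in $\w$. By \eref{s2} there is no term of type $(2,0)$. By the last two paragraphs every other term depends only on $\ell$ and on earlier terms of $s$. In the axial gauge $e^{\w_b}$ is a product of $O(\<b\>)$ factors $e^{\pm F_q(V)}$. Substitute the resulting Taylor series for $\w_b$. This does not lower $m$ or change $l$, and it causes an error $O(\delta^{20})$, as in Lemma \ref{lemtay}. Drop the terms with $m=0$, call the result $\mathcal N$, and put $s'=\tilde s+\mathcal N$. All operations used are continuous, so a) holds.

The total error in the exponent is $O(\beta M^3\delta^{20})=O(M^{-4})$. The image measure in b) therefore has density $z\,e^{-\beta'S'}(1+O(M^{-4}))$ on $\Omega(\delta')$, for some constant $z$. Its mass is at most one, and b) follows.
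\end{proof}

\begin{proof}[Proof of Theorem \ref{thmeff}] Let $s^{(0)}$ be the Taylor polynomial of $\sum\sigma(e^{F_p})$, summed over the three plaquettes at the origin. Its quadratic part is $\mathsf s_1$, and \eref{upper} holds for $k=0$. Define $s^{(k+1)}=(s^{(k)})'$ with $\ell=N/N_k$.

The terms of type $(2,0)$ converge. Suppose that all terms earlier than $(m,l)$ converge. Then $\mathcal N_{m,l}$ converges in \eref{tri}, and so does $\mathcal L_\ell$. By Lemma \ref{lemcon} the sequence $s^{(k)}_{m,l}$ is bounded in every norm $\|\cdot\|_a$ and converges in $\|\cdot\|_0$ to $(1-\mathcal L_\infty)^{-1}\lim\mathcal N_{m,l}$. Hence it converges in every norm. By the same induction the limit does not depend on $s^{(1)}$. Since the sequence $s^{(k)}$ is bounded, part b) of Proposition \ref{propstep} applies with uniform constants. Its iteration gives \eref{upper}.
\end{proof}

\section{Absence of large fields}\label{seclarge}

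Let $\G_k$ be the event that $U_j\in\Omega(\delta_j/2)$ for all $j\le k$.

\begin{theorem}\label{thmlarge} For all levels $N_k$ larger than a constant,
\begin{equation}
\mu_N(\G_k^c)\le\exp(-N_k^\kappa). \label{large}
\end{equation}
Consequently the law of $U_k$ is within $CN_k^{-4}$ of $\nu_k$ in total variation.
\end{theorem}

\begin{remark}{\rm (Strategy) At each level we improve the bound $\delta/2$ on the curvature to $\ep\delta$. This costs a square root in the probability. The loss is affordable because the exponent required at the next level is smaller by the factor $L^\kappa\ge3$.}
\end{remark}

In this section and the next, $M=N_k$, $\ell=N/N_k$, and $S$ is the action of $s^{(k)}$. Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to one near $0$ and supported in the unit ball. For $R\ge1$ define convolution operators by the symbols
\begin{equation}
\chi_R=\chi(R\theta),\quad G_R=(1-\chi_R)\,d(D_\ell+dd^*)^{-1},\quad\Gamma=d(D_\ell+dd^*)^{-1}d^*.
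\end{equation}
By \eref{ell} the smooth symbol $D_\ell+dd^*$ is comparable to $|\theta|^2$, and $0\le\Gamma\le1$. Derivatives of $G_R(\theta)$ of order $j$ are $O(R^{1+j})$. Therefore
\begin{equation}
|G_R(p,e)|\le C_aR\,\<(p-e)/R\>^{-a}. \label{GR}
\end{equation}

\begin{lemma}\label{lemrep} For $U\in\Omega(\delta)$, in the axial gauge at $0$,
\begin{equation}
F_p=(\chi_RF)_p+(G_R\n S)_p+O(\delta^2R^6\<p\>^2). \label{rep}
\end{equation}
\end{lemma}

\begin{proof} Since $D_\ell$ annihilates exact forms, $G_RD_\ell=(1-\chi_R)d$. By Lemma \ref{lemtay}, $\n_eS=(D_\ell\alpha)_e+O(\delta^2\<e\>^2)$. Combine these with \eref{ax} and \eref{GR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmlarge}] Let $\Theta$ be the reflection $x_\mu\mapsto-x_\mu$. Every plaquette lies in one of the two closed halves of the torus bounded by the planes $x_\mu=0$ and $x_\mu=N/2$. Given the links in these planes, the two halves are therefore independent under $\mu_N$, and $\Theta$ exchanges their laws.

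This is reflection positivity. It implies the chessboard estimate \cite{FILS}: if an event $E$ depends only on the links of a unit cube and is invariant under the symmetries of the cube, then $\mu_N(E)\le\mu_N(\bigcap_x\tau_xE)^{1/N^3}$. Let $E$ be the event that some face of the cube has holonomy farther than $\delta/2$ from $1$. On $\bigcap\tau_xE$ the sum of the $\sigma(U(\p p))$ is at least $c\delta^2N^3$. Restricting all links to a $\beta^{-1/2}$ neighborhood of $1$ shows that $Z_N\ge\beta^{-CN^3}$. So $\mu_N(E)\le\beta^Ce^{-cN^{2\kappa}}$, and \eref{large} holds for $k=0$.

Assume \eref{large} for $k$. Let $\eta>0$ be a small constant and let $Y\in\kf$ be a unit vector. Consider the set where $U\in\Omega(\delta/2)$ and $(Y,\n_eS)>\eta\delta$. The translation $U_e\mapsto e^{-c\eta\delta Y}U_e$ preserves Haar measure, maps this set into $\Omega(\delta)$, and lowers $S$ by at least $c'\eta^2\delta^2$. By \eref{upper}, the event $\G'=\G_k\cap\{\max_e|\n_eS(U_k)|\le\eta\delta\}$ thus satisfies
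\begin{equation}
\mu_N(\G'^c)\le e^{-M^\kappa}+CM^3e^{-c_\eta M^{2\kappa}}\le2e^{-M^\kappa}.
\end{equation}
On $\G'$, for parallel plaquettes $p,p'$ within distance $3$ of the origin, \eref{rep} gives
$$|F_p-F_{p'}|\le C\delta(R^{-1}+R^4\eta+R^6\delta).$$
Given $\ep>0$, choose first $R$ and then $\eta$ so that this is at most $\ep\delta$ for large $M$.

We need a parallel transport from the reflection plane that uses only one half of the torus. With $e_\mu$ the unit vector, put
$$h_0=U_0([0,e_\mu]),\qquad h_{j+1}=h_j\,U_j([e_\mu,Le_\mu]).$$
On $\G_k$, \eref{av} gives $|h_k-U_k([0,e_\mu])|\le C\sum_{j<k}\delta_j\le C\delta$. Let $p$ be the plaquette of level $M$ at $e_\mu$ which spans the directions $\mu,\nu$. Put
$$Y={\rm Ad}(h_k)\log U_k(\p p),$$
where the logarithm is set equal to zero away from a neighborhood of $1$. All blocks involved lie in $0\le x_\mu\le N/2$. So $Y$ and $Y\circ\Theta$ are conditionally independent and identically distributed.

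The reflection carries $\p p$ to the {\it reversed} boundary of the parallel plaquette $p'$ at $-2e_\mu$. Hence on $\G'$
$$|Y+Y\circ\Theta|=|F_p-F_{p'}|+O(\delta^2)\le2\ep\delta.$$
For any component $Y^a$ and either sign, conditional independence and Jensen's inequality now give
$$\mu_N(\pm Y^a>\ep\delta)^2\le\mu_N\big(\pm Y^a>\ep\delta,\ \pm Y^a\circ\Theta>\ep\delta\big)\le2e^{-M^\kappa}.$$
The law of $U_k$ is translation invariant. So $\G_k$ holds and $U_k\in\Omega(\ep\delta\dim K)$, except with probability $CM^3\exp(-M^\kappa/2)$. Choose $\ep$ so that $C_1\ep\dim K\le1/2$. Then \eref{av} and \eref{L} yield
$$\mu_N(\G_{k+1}^c)\le CM^3e^{-M^\kappa/2}\le e^{-(M/L)^\kappa}.$$
This completes the induction. The last assertion follows from \eref{upper}.
\end{proof}

\section{Quadratic forms in the curvature}\label{secquad}

From now on $R=M^{1/20}$.

\begin{theorem}\label{thmquad} $($Law of large numbers$)$ Let $P(F)=\sum P_{pq}(F_p,F_q)$ be a real symmetric quadratic form in the variables with $|p|,|q|\le R$. Suppose that $\sum_{p,q}|P_{pq}|\le1$ and $\max_p\sum_q|P_{pq}|\le\ep$. Put $\bar P=\hbar\sum\Gamma(p,q)\,{\rm tr}P_{pq}$. Then
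\begin{equation}
E\Big[|P(F(U_k))-\bar P|^2;\ U_k\in\Omega(\delta)\Big]\le C\delta^4(\ep+R^{-1/2}).
\end{equation}
\end{theorem}

We first show that the long wave part in \eref{rep} is small.

\begin{lemma}\label{lemlow} With $\nu_k$ probability at least $1-CM^{-4}$, one has $|(\chi_RF)_p|\le C\delta R^{-1/2}$ for all $|p|\le R$.
\end{lemma}

\begin{proof} Choose a level $N_{k+m}=M/\rho$ with $\rho\asymp R^{1/2}$. By Theorem \ref{thmlarge} we may assume that $U_{k+m}\in\Omega(\rho^{1/2}\delta)$. In the axial gauge $|\alpha|\le C\delta R^2$ on the ball of radius $R^2$. One averaging multiplies the supremum of a small potential by at most $5L$ and differs from its linearization by a quadratic error. Since $(5L)^m\le\rho^2$, on half of this ball the potential of $U_{k+m}$ equals $Q_\rho\alpha$, plus an exact form, plus $O(\rho^4\delta^2R^4)$. The last term is $O(\delta)$. Hence $|Q_\rho^{(2)}F|\le C\rho^{1/2}\delta$ there.

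The columns of $\rho\,Q_\rho^{(2)}$ sum to one, and the kernel of $\chi_R$ varies on the scale $R$. So
$$(\chi_RF)_p=\rho\sum_q\chi_R(p-\rho q)\,(Q^{(2)}_\rho F)_q+O(\delta\rho/R),$$
where $q$ runs over the coarse plaquettes parallel to $p$. The distant ones are negligible, and $\sum_q|\chi_R(p-\rho q)|\le C\rho^{-3}$. The right side is therefore $O(\delta\rho^{-3/2}+\delta\rho/R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmquad}] Let $\Psi=P(F)-\bar P$, so that $|\Psi|\le C\delta^2$. By Theorem \ref{thmlarge} we may compute with $\nu_k$. We may also insert a product $\phi$ of smooth plaquette cutoffs which equals one on $\Omega(\delta/2)$, is supported inside $\Omega(\delta)$, and has $|\n_e\phi|\le C/\delta$. Since $\delta R^8\le R^{-1/2}$, Lemmas \ref{lemrep} and \ref{lemlow} give
\begin{equation}
E[\phi\Psi P(F)]=\sum_{p,q,e}G_R(p,e)\,E[\phi\Psi P_{pq}(\n_eS,F_q)]+O(\delta^4R^{-1/2}). \label{q1}
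\end{equation}
By \eref{GR} we may keep only the links with $|e|\le M/4$. For these, $\n_e$ in the axial gauge generates a left or right translation of $U_e$ in a direction determined by other links. It preserves Haar measure, and so $E[\Phi\n_eS]=\hbar E[\n_e\Phi]$ for $\Phi$ supported inside $\Omega(\delta)$.

For $|q|\le R$ we have $\n_eF_q=d(q,e)\,{\rm Id}+O(\delta R)$, and this derivative vanishes for all but $O(R)$ links. With $\Gamma_R=G_Rd^*=(1-\chi_R)\Gamma$ it follows that
$$\sum_eG_R(p,e)\n_eF_q=\Gamma_R(p,q)\,{\rm Id}+O(\delta R^3).$$
Moreover $|\Gamma_R(p,q)-\Gamma(p,q)|\le CR^{-3}$.

Integrate by parts in \eref{q1}. The derivative of $F_q$ contributes $E[\phi\Psi]\bar P+O(\delta^4R^{-3})$. The derivative of $\Psi$ contributes
$$2\hbar E[\phi\,(PF,\Gamma_RPF)]+O(\delta^5R^3),$$
and $\|PF\|_2^2\le\|PF\|_1\|PF\|_\infty\le\ep\delta^2$. The derivative of $\phi$ is supported on a set of probability $O(M^{-4})$ and contributes $O(\delta^4R^4M^{-4})$. Thus $E[\phi\Psi^2]\le C\delta^4(\ep+R^{-1/2})$.
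\end{proof}

\section{Comparison of adjacent scales}\label{seccomp}

In this section $M=N_k$, $r=1/M$ and $\tau=t+r^2$. Let $\A$ and $\A'$ be two interpolations. For $U\in\Omega(\delta)$ let $A(t)$ be the solution of \eref{ymh} over $\T$ with initial value $A_0=\A'(\bar U)$. Write $B$ for its curvature, $\n$ for its covariant derivative, and $\Delta_A=\sum\n_j^2$. The symbol $\#$ denotes bilinear products built from commutators.

\begin{theorem}\label{thmcomp} There is a set $\mathcal E\subset\Omega(\delta)$, with $\mu_N(U_k\notin\mathcal E)\le CM^{-1/200}$, for which the following holds. Suppose that $U\in\mathcal E$, that $t_0\le1$, and that
\begin{equation}
\|B(t)\|_\infty\le\tau^{-3/4-\kappa},\qquad0\le t\le t_0. \label{hyp}
\end{equation}
Then the solution with initial value $\A(U)$ is gauge equivalent at each time $t\le t_0$ to $A(t)+a(t)$, where
\begin{equation}
\|a\|_\infty+\tau^{1/2}\|\n a\|_\infty\le C(\delta\tau^{-1/2}+r^\kappa\tau^{-1/4})\le C'r^\kappa\tau^{-1/4-\kappa}. \label{comp}
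\end{equation}
\end{theorem}

\begin{remark}{\rm (Strategy) The initial difference has the large size $\delta/r$. Its linear part is a covariant divergence and decays accordingly. The remainder has size $r^{-3\kappa}$, which is nearly bounded. After a short time it is essentially a spatial average of quadratic forms, and Theorem \ref{thmquad} shows that it is then small.}
\end{remark}

\subsection{The initial difference}

We use lattice units, in which the spacing of $U$ is one.

The following {\it matching} operation will be needed. Suppose given two connections over $\R^j$ with small curvature, and identifications $h_y$ of their fibers at the points $y$ of a lattice which nearly intertwine the holonomies along links. Transport $h_y$ along segments to obtain identifications $h_y(x)$ at nearby points. Let $\varphi(x-y)$ be a smooth partition of unity, with $\varphi$ even, compactly supported, and zero at all nonzero lattice points. Then $\Pi(\sum_y\varphi(x-y)h_y(x))$ is a smooth isomorphism of the two bundles which extends the $h_y$. It is independent of frames, commutes with reflections, and is inverted when the two connections are exchanged.

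\begin{lemma}\label{lemint} An interpolation exists.
\end{lemma}

\begin{proof} On each lattice line in direction $1$ the links determine a framed connection up to isomorphism. Match two lines which are adjacent in direction $2$, using the links between them. This puts their connections $A^0,A^1$ on one bundle. On the strip between them take $(1-\eta(x_2))A^0+\eta(x_2)A^1$, where $\eta$ is smooth, vanishes near $0$, and satisfies $\eta(1-s)=1-\eta(s)$. The strips join smoothly to give connections on the lattice planes. Repeat the construction for planes adjacent in direction $3$. Each operation is local, smooth and symmetric, and reproduces the given links.
\end{proof}

Call a tensor field $w$ with values in the adjoint bundle of $A_0$ {\it local} if it is constructed from $U$ covariantly under gauge transformations and translations by $L\Z^3$, and depends smoothly on finitely many nearby links as in Definition \ref{defint}. If $w$ vanishes for $U=1$, then $w$ and its covariant derivatives are $O(\delta)$. In the radial gauge of $A_0$ at the origin one has
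\begin{equation}
w(x)=\sum_pk_p(x)F_p+O(\delta^2\<x\>^2). \label{loc}
\end{equation}
The kernels $k_p$ are smooth, Ad equivariant, periodic in $(x,p)$, and supported near $p$. To obtain \eref{loc}, expand $w$ in the axial gauges at the nearby coarse sites and patch with a partition of unity. Passing to the gauges at the origin then introduces relative rotations of size $O(\delta\<x\>^2)$. If $w$ vanishes to second order, then in the same way it is an equivariant quadratic form of finite range in $F$, up to an error $O(\delta^3\<x\>^2)$.

\begin{lemma}\label{leminit} $\A(U)$ is isomorphic to $A_0+a_0$, where
\begin{equation}
(a_0)_\mu=\sum_j\n_j(\psi_0)_{j\mu}+(v_0)_\mu.
\end{equation}
The fields $\psi_0$ and $v_0$ are local and vanish for $U=1$, the latter to second order.
\end{lemma}

\begin{proof} Match the two connections by their frames on $L\Z^3$. Their difference $a_0$ is local and vanishes for $U=1$. Let $k_p$ be its kernel in \eref{loc}, and put $c_p=\int k_p\,dx$. We will show that $c$ is coexact.

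Let $\alpha$ be a finitely supported lattice 1-form. Its linearized interpolation has compactly supported curvature. It can therefore be represented by a compactly supported 1-form whose link integrals are $\alpha$. Two such representatives have the same integral over $\R^3$, because $H^1_c(\R^3)=0$. Choose representatives for single links covariantly under translation. Their sum over all links of direction $\mu$ is closed, since a constant lattice form is exact. It is periodic and has the periods of $dx^\mu$, so its mean is $dx^\mu$. It follows that the $\mu$ component of the interpolation of $\alpha$ has integral $\sum_x\alpha_\mu(x)$.

For the coarse connection the corresponding integral is $L^2\sum_y(Q_L\alpha)_\mu(y)$, which is the same number. Thus $\sum c_p(d\alpha)_p=0$ for all $\alpha$. That is, $d^*c=0$.

A constant $F$ is invariant under $x\mapsto-x$. The periodic 1-form $\sum k_pF_p$ is then also invariant, and so has mean zero. Hence the periodic form $c$ has mean zero. By Hodge theory on $(\Z/L)^3$, $c=d^*b$ for a periodic function $b$ on cubes $z$. Let $\varphi$ be a bump function of integral one, and subtract $\sum_zd(z,p)b_z\varphi(x-z)$ from $k_p$. This does not change $\sum k_pF_p$ for closed $F$, and it makes $\int k_p=0$. Therefore $k_p={\rm div}\,l_p$, with $l_p$ smooth, compactly supported, periodic and equivariant.

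Define $\psi_0(x)=\sum_pl_p(x)F_p(x)$, where $F_p(x)$ is $\log U(\p p)$ transported to $x$ along a segment. Then $v_0=a_0-{\rm div}_{A_0}\psi_0$ has no linear part.
\end{proof}

\subsection{The augmented equation}

We return to the unit torus. The augmented equation relative to the background $A(t)$ is
$$\p_t(A+a)=-d_{A+a}^*B_{A+a}-d_{A+a}d_A^*a,\qquad a(0)=a_0.$$
The last term is an infinitesimal gauge transformation. As in \cite{G}, the solution of $h'h^{-1}=d_A^*a$ converts $A+a$ into the solution of \eref{ymh}. Since $A$ itself solves \eref{ymh}, the Weitzenb\"ock formula gives
\begin{equation}
\p_ta=\Delta_Aa+B\#a+a\#\n a+a\#a\#a. \label{aug}
\end{equation}
This semilinear parabolic system has a smooth solution for as long as $a$ stays bounded.

\begin{lemma}\label{lemreg} $($Derivatives$)$ Assume \eref{hyp}. Let $w$ be $B$, or a solution of $\p_tw=\Delta_Aw$, or a solution of \eref{aug} with $\|w\|_\infty\le C\tau^{-1/2}$. Suppose that $\|w(t)\|_\infty\le m(t)$, where $m$ is a positive combination of fixed powers of $\tau$, and that $\|\n^jw(0)\|_\infty\le C_jr^{-j}m(0)$ for all $j$. Then $\|\n^jw(t)\|_\infty\le C_j'\tau^{-j/2}m(t)$.
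\end{lemma}

\begin{proof} Rescale so that $\tau=1$ at the time in question, and consider the preceding time interval of length $1/2$, cut off at $t=0$. There $B$ is bounded and $m$ is comparable to a constant. If the interval contains $0$ then $r$ is comparable to one. For $w=B$ the assertion is Bernstein's estimate for $\p_tB=\Delta_AB+B\#B$; see \cite{We}. Its hypothesis holds with $m=\tau^{-3/4-\kappa}$, since $\|\n^jB(0)\|_\infty\le C_j\delta r^{-2-j}$. Consequently $A$ is bounded in $C^\infty$ on each unit ball, in the gauge which is radial at the beginning of the interval. The other cases now follow from local parabolic regularity, the nonlinear terms being regarded as linear terms with bounded coefficients.
\end{proof}

Let $\psi$ solve $\p_t\psi=\Delta_A\psi$ with initial value $\psi_0$, and write
$$a=u+v,\qquad u={\rm div}_A\psi.$$
The maximum principle and Lemma \ref{lemreg} give $\|\n^j\psi\|_\infty\le C_j\delta\tau^{-j/2}$. Commuting $\n$ with $\p_t-\Delta_A$, we find
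\begin{align}
(\p_t-\Delta_A)v&=f+B\#v+a\#\n v+v\#\n u+(a\#a\#a-u\#u\#u), \label{veq}\\
f&=B\#\n\psi+\n B\#\psi+u\#\n u+u\#u\#u.
\end{align}
Here $\|f\|_\infty\le C\delta\tau^{-5/4-\kappa}$, and so
\begin{equation}
\int_s^{t_0}\|f\|_\infty dt\le Cr^{-3\kappa}(1+s/r^2)^{-1/4}. \label{fint}
\end{equation}

In the next two lemmas we assume \eref{hyp} and work on an initial time interval on which
\begin{equation}
\|a(t)\|_\infty\le\tau^{-1/4-\kappa}. \label{boot}
\end{equation}

\begin{lemma}\label{lemdom} $($Domination$)$ For $s<t$, with $\Delta$ the scalar Laplacian,
\begin{equation}
|v(t)|^2\le Ce^{(t-s)\Delta}|v(s)|^2+C\Big(\int_s^t\|f\|_\infty\Big)^2. \label{dom}
\end{equation}
In particular $\|v(t)\|_\infty\le Cr^{-3\kappa}$.
\end{lemma}

\begin{proof} Take the inner product of \eref{veq} with $v$. The term $a\#\n v$ is absorbed by $|\n v|^2$, at the cost of $C|a|^2|v|^2$. Each of $|B|$, $|a|^2$, $|u|^2$, $|\n u|$ is at most $C\tau^{-3/4-\kappa}$. So for any $m>0$
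$$(\p_t-\Delta)|v|^2\le\big(C\tau^{-3/4-\kappa}+m^{-1}\|f\|_\infty\big)|v|^2+m\|f\|_\infty.$$
If $m\ge\int_s^t\|f\|_\infty$ then the coefficient of $|v|^2$ has a bounded time integral, and the maximum principle gives \eref{dom}. For the last assertion take $s=0$ and use \eref{fint} and $\|v_0\|_\infty\le C\delta^2/r$.
\end{proof}

\subsection{The initial layer}

\begin{lemma}\label{lemlayer} There is a set $\mathcal E\subset\Omega(\delta)$, with $\mu_N(U_k\notin\mathcal E)\le CM^{-1/200}$, such that if $U\in\mathcal E$, and if \eref{hyp} and \eref{boot} hold up to the time $t_1=Rr^2$, then $\|v(t_1)\|_6\le r^\kappa$.
\end{lemma}

\begin{proof} Use lattice units, so that $0\le t\le R$, and put $\delta_*=M^{-1/2+2\kappa}$. By Lemma \ref{lemreg} the fields $B,\psi,a$ and their covariant derivatives are $O(\delta_*)$. By Lemma \ref{lemdom}, $v=O(\delta_*^2)$. Local regularity for \eref{veq} then gives $\n v=O(\delta_*^2)$.

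Fix a point $x$ and take the nearest coarse site as origin. Lift to $\R^3$ and use the radial gauge of $A_0$. There $|A(t,y)|\le C\delta_*(R+|y|)$ and $|\p A(t,y)|\le C\delta_*(R+|y|)^2$. If $w$ is one of $B,\n B,\psi,\n\psi,\n^2\psi$, it follows that $(\p_t-\Delta)w=O(\delta_*^2(R+|y|)^2)$. The initial value of $w$ is local. Duhamel's formula and \eref{loc} give
\begin{equation}
w(t,y)=\sum_p(e^{t\Delta}k_p)(y)F_p+O\big(\delta_*^2R(R+|y|)^2\big). \label{lin}
\end{equation}
Let $f_2$ be obtained by inserting these linear expressions into the three bilinear terms of $f$, and let $v_2$ be the quadratic part of $v_0$. By \eref{veq}, $(\p_t-\Delta)v=f_2+O(\delta_*^3R(R+|y|)^2)$, and the same is true with $f$ in place of $f_2$.

Put $R_1=M^{1/200}$. Apply Duhamel's formula, using $f_2$ for $t\le R_1$ and using $f$ with \eref{fint} for $t\ge R_1$. We get
\begin{gather}
|v(R,x)|\le|P_x(F)|+C\delta_*^2(R_1^{-1/4}+\delta_*R^4), \label{vP}\\
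P_x(F)=\Big(e^{R\Delta}v_2+\int_0^{R_1}e^{(R-t)\Delta}f_2(t)dt\Big)(x). \notag
\end{gather}
$P_x$ is a $\kf$ valued quadratic form with nonrandom coefficients. Both $\sum_p|e^{t\Delta}k_p(y)|$ and $\int|e^{t\Delta}k_p|dy$ are bounded, and the heat kernel at time $R-t$ is at most $CR^{-3/2}$. So the coefficients of $P_x$ have total absolute sum $O(R_1)$ and row sums $O(R_1R^{-3/2})$. Those with an index beyond distance $R$ are smaller than any power of $1/M$, and we drop them.

Each coefficient is an equivariant bilinear map $\kf\times\kf\to\kf$. Its trace is an invariant vector and is therefore zero. Theorem \ref{thmquad}, applied to the components of $P_x$, gives
$$E\big[M^2|P_x(F)|^2;\ U_k\in\Omega(\delta)\big]\le CM^2\delta^4R_1^2R^{-1/2}=CM^{4\kappa-3/200}.$$
Let $\mathcal E$ be the set of $U\in\Omega(\delta)$ for which the mean of $M^2|P_x(F)|^2$ over $x$ is at most $M^{-1/400}$. Markov's inequality gives the asserted probability.

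Passing to the unit torus multiplies $v$ by $M$. On $\mathcal E$, \eref{vP} then yields $\|v(t_1)\|_2\le CM^{4\kappa-1/800}$. Since $\kappa\le10^{-5}$,
$$\|v(t_1)\|_6\le\|v(t_1)\|_2^{1/3}\|v(t_1)\|_\infty^{2/3}\le CM^{4\kappa-1/2400}\le M^{-\kappa}.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcomp}] Inequality \eref{boot} holds strictly at $t=0$. Consider the largest initial interval in $[0,t_0]$ on which it holds. For $t\le2t_1$ we have $\tau\le r$, and so $\|v\|_\infty\le Cr^{-3\kappa}\le Cr^\kappa\tau^{-1/4}$. For $t\ge2t_1$ use \eref{dom} with $s=t_1$ and the bound $\|e^{t\Delta}\|_{3\to\infty}\le Ct^{-1/2}$. With Lemma \ref{lemlayer} and \eref{fint} this gives
$$\|v(t)\|_\infty\le Cr^\kappa t^{-1/4}+Cr^{-3\kappa}R^{-1/4}\le Cr^\kappa\tau^{-1/4}.$$
Also $\|u\|_\infty\le C\delta\tau^{-1/2}\le Cr^\kappa\tau^{-1/4-\kappa}$. So the bound on $\|a\|_\infty$ in \eref{comp} holds on our interval. For large $M$ it is strictly better than \eref{boot}, and the interval is therefore all of $[0,t_0]$. Lemma \ref{lemreg} supplies the bound on $\n a$.
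\end{proof}

\section{Passage to the limit}

For $0<t_0\le1$ let $\mathcal K(t_0)$ be the set of elements of $\X$ which satisfy $\|B(t)\|_\infty\le t^{-3/4-\kappa}$ for $0<t\le t_0$.

\begin{lemma}\label{lemcpt} $\mathcal K(t_0)$ is compact, and $\|B(t)\|_2$ is continuous on it for each $t$. For every $\ep>0$ there is an $\ep'>0$ such that two elements of $\mathcal K(t_0)$ are within distance $\ep$ whenever $\inf_h\|A_1(t)-A_2(t)^h\|_\infty\le\ep't^{-1/2}$ for all $t\le t_0$.
\end{lemma}

\begin{proof} Let $m$ be the maximum of $\|B\|_\infty$ over an interval $[t_0/2,T]$, attained at time $t$. If $m$ is large then $t\geq t_0$, and $(\p_t-\Delta)|B|^2\le Cm|B|^2$ on $[t-1/m,t]$. Since the energy decreases, $m^2\le Cm^{3/2}\|B(t_0/2)\|_2^2$. Thus $\|B(t)\|_\infty$ is bounded for $t\ge t_0$, uniformly over $\mathcal K(t_0)$. By Bernstein's estimate all the $\n^jB$ are uniformly bounded on compact time intervals.

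We use Uhlenbeck's theorem in the following form \cite{Uh}, \cite[Section 2.3]{DK}: a sequence of connections on a closed manifold, whose curvatures are bounded together with all covariant derivatives, has a subsequence that converges smoothly after gauge transformations. Apply it at $t=1$ and integrate \eref{ymh} in time. A further subsequence then converges smoothly on compact subsets of $(0,\infty)\times\T$. This proves the first two assertions. The last follows from compactness, because a solution is determined by its restriction to $(0,t_0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Parts 1), 2) and 3)] Use the given interpolation at level $N$, and that of Lemma \ref{lemint} at all other levels. For a level $M=N_k$ let $X^M$ be the solution issuing from $U_k$, with curvature $B^M$. Thus $X^N=X_N$. Fix a large level $M_0=2L^j$ and put $t_0=M_0^{-2}$.

By Theorems \ref{thmlarge} and \ref{thmcomp}, with probability at least $1-CM_0^{-1/200}$ the field of level $M_0$ lies in its set $\Omega(\delta)$ and each finer field lies in its set $\mathcal E$. Assume this. We claim that for $t\le t_0$ and $M\ge M_0$
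\begin{equation}
\|B^M(t)\|_\infty\le C(t+M^{-2})^{-3/4-\kappa}\sum_{M_0\le N_i\le M}N_i^{-\kappa}. \label{ind}
\end{equation}
For $M=M_0$ the initial curvature is $O(M_0^{3/2+\kappa})$. By the maximum principle it at most doubles before time $t_0$, and \eref{ind} follows. If $M_0$ is large then $C$ times the sum in \eref{ind} is at most one. So \eref{ind} at one level implies \eref{hyp} for the next finer level. The curvature of $A+a$ is $B+d_Aa+a\wedge a$. Hence \eref{comp} gives \eref{ind} at that level, and the claim is proved.

In particular every $X^M$ lies in $\mathcal K(t_0)$. The sequence $X_N$ is therefore tight, and every limit point satisfies 3). Summation of \eref{comp} over the levels shows that the orbits of $X_N$ and $X^M$ at time $t\le t_0$ are within $CM^{-\kappa}t^{-1/2}$ of each other. Let $\Phi$ be a bounded Lipschitz function on $\X$. Since $M_0$ is arbitrary, Lemma \ref{lemcpt} gives
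\begin{equation}
\lim_{M\to\infty}\limsup_{N\to\infty}E|\Phi(X_N)-\Phi(X^M)|=0. \label{cauchy}
\end{equation}

For fixed $M=2L^j$ the index $k$ with $N_k=M$ tends to infinity with $N$. By Theorem \ref{thmeff}, $\nu_k\to\nu_{M,s^\infty}$ in total variation. Let $\Phi_M$ be the expectation of $\Phi(X^M)$ when the field of level $M$ is given the law $\nu_{M,s^\infty}$. By Theorem \ref{thmlarge} and \eref{cauchy},
$$\lim_{M\to\infty}\limsup_{N\to\infty}|E\Phi(X_N)-\Phi_M|=0.$$
So $E\Phi(X_N)$ converges, and its limit is $\lim\Phi_M$. This proves 1).

The numbers $\Phi_M$ depend neither on $\sigma$ nor on the given interpolation. A symmetry of the cube preserves $\mu_N$ and carries one interpolation to another, so it preserves $\mu$. A translation by a triadic rational vector preserves the law of $X_N$ for large $N$. Such translations are dense, and translations act continuously on $\X$. This proves 2).
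\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Part 4)] Fix a small $t$ and let $N$ be large. Take for $M_0$ the largest level with $M_0^{-2}\ge t$, and work on the event of the preceding proof. Choose a level $M$ with $T:=tM^2\asymp M^{1/1000}$. Summing the first bound in \eref{comp} over the finer levels, we obtain
\begin{equation}
\big|\,\|B^N(t)\|_2-\|B^M(t)\|_2\big|\le Ct^{-3/4}(M^\kappa T^{-1/4}+M^{-\kappa})\le Ct^{-3/4}M^{-\kappa}. \label{e1}
\end{equation}

Now use the lattice units of level $M$. The derivation of \eref{lin} applies to $B^M(T,y)$, with kernels $k_p$ which are covariant under all integer translations. Their Fourier transform satisfies $\hat k(0)={\rm Id}$. Indeed, the linearized interpolation of a constant $F$ has a closed periodic curvature with fluxes $F$, and hence with mean $F$.

The mean of $|B^M(T,y)|^2$ over a cube of side $[R/4]$ at the origin is thus a quadratic form $P(F)$, up to an error $O(\delta_*^3R^3)$. The coefficients of $P$ have bounded total sum and row sums $O(R^{-3})$, and those beyond distance $R$ are negligible. By \eref{ell}, $\Gamma(\theta)$ differs by $O(|\theta|)$ from a projection of rank two. Therefore
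$$\bar P=\frac{\hbar\dim K}{(2\pi)^3}\int_{\R^3}e^{-2T|\theta|^2}\big(2+O(|\theta|)\big)d\theta=\frac{2\hbar\dim K}{(8\pi T)^{3/2}}\big(1+O(T^{-1/2})\big).$$
Theorem \ref{thmquad} bounds the expectation of $|P(F)-\bar P|$ over $\Omega(\delta)$ by $C\delta^2R^{-1/4}$, which is at most $CM^{-1/100}\bar P$.

Average over the position of the cube and return to the unit torus. This multiplies $|B|^2$ by $M^4$, and $M^4\hbar T^{-3/2}=g^2t^{-3/2}$. By Markov's inequality and \eref{e1} there is a $c>0$ such that, with probability at least $1-Ct^c$, $X_N$ lies in $\mathcal K(M_0^{-2})$ and
$$\Big|\,t^{3/2}\|B^N(t)\|_2^2-2g^2(8\pi)^{-3/2}\dim K\,\Big|\le Ct^c.$$
By Lemma \ref{lemcpt} these conditions define a closed subset of $\X$. So the same bound holds under $\mu$. The Borel-Cantelli lemma gives \eref{free} along the sequence $t_j=j^{-2/c}$. Since $t_{j+1}/t_j\to1$ and $\|B(t)\|_2$ is monotone, \eref{free} follows.
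\end{proof}

\end{document}
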